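# The Sample Complexity of Single-Item Revenue Maximization, up to Constant Factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cole and Roughgarden asked how many samples are needed to learn a $(1-\epsilon)$-optimal single-item auction for $n$ independent, non-identical, $\alpha$-strongly regular bidders. We determine the minimax revenue loss up to a universal constant factor, for every $n$, every sample size and every $\alpha\in[0,1]$. For monotone hazard rate (MHR) bidders and $\epsilon\le c/\log(2n)$, the sample complexity is $\Theta(n/(\epsilon\log (2n))^{3/2})$; the best previous upper bound was $\tilde O(n/\epsilon^2)$. For regular bidders it is $\Theta(n/\epsilon^3)$, with no logarithmic factors. One simple auction, which does not know $\alpha$, attains all of these bounds.

## 1. Introduction

One item is sold to $n$ bidders with independent values $V_i\sim F_i$. The seller sees $m$ independent samples from each $F_i$ and then chooses an auction to run on fresh values. Auctions are dominant-strategy truthful and individually rational, with nonnegative payments. Let $\mathrm{Rev}$ be the expected revenue of the chosen auction, conditional on the samples. Let $\mathrm{OPT}$ be the optimal expected revenue when the $F_i$ are known.

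A distribution with density $f$ is *$\alpha$-strongly regular* [CR] if $\varphi(z)-\alpha z$ is nondecreasing, where $\varphi(z)=z-(1-F(z))/f(z)$. The cases $\alpha=0$ and $\alpha=1$ are the regular and MHR distributions. Write $\mathcal D_\alpha$ for this class, allowing an atom at the top of the support as in the examples of [CR] (see Section 2). Define

$$
\mathrm{Reg}(n,m,\alpha)=\inf_{\text{learners}}\ \sup_{F_1,\dots,F_n\in\mathcal D_\alpha,\ \mathrm{OPT}>0}\Big(1-\frac{\mathbb E\,\mathrm{Rev}}{\mathrm{OPT}}\Big).
$$

The *sample complexity* is the least $m$ with $\mathrm{Reg}(n,m,\alpha)\le\epsilon$. Throughout, $c$, $C$ and the constants in $\lesssim$, $O$ and $\Theta$ are universal.

### Previous results

Cole and Roughgarden [CR] proved that $O(n^{10}\epsilon^{-7}\log^3(n/\epsilon))$ samples suffice. After improvements by Morgenstern and Roughgarden [MR] and Devanur, Huang and Psomas [DHP], the best multi-bidder bounds we know of are those of Guo, Huang and Zhang [GHZ]. The table compares them with ours, at constant confidence and for small $\epsilon$.

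| Class | Lower bound [GHZ] | Upper bound [GHZ] | This paper |
|---|---|---|---|
| MHR | $\tilde\Omega(n\epsilon^{-3/2})$ | $O(n\epsilon^{-2}\log\frac1\epsilon\log^2\frac n\epsilon)$ | $\Theta(n(\epsilon\log (2n))^{-3/2})$ |
| Fixed $\alpha\in(0,1)$ | as for MHR | as for regular | $\Theta_\alpha(n\epsilon^{-3/2})$ |
| Regular | $\Omega(n\epsilon^{-3})$ | $O(n\epsilon^{-3}\log^2\frac n\epsilon)$ | $\Theta(n\epsilon^{-3})$ |

The often quoted $\tilde\Omega(n\epsilon^{-2})$ bound of [GHZ] concerns *discrete* MHR distributions, which are a different class from the one in [CR].

The exponent $3/2$ was known to be achievable for a single bidder. Huang, Mansour and Roughgarden [HMR] proved the single-bidder bounds $\tilde\Theta(\epsilon^{-3/2})$ for fixed $\alpha>0$ and $\Omega(\epsilon^{-3})$ for $\alpha=0$. Jin, Tang, Wang and Zhang [JTWZ] recently removed the remaining logarithms for one MHR or regular bidder.

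### New results

For $m\ge1$ put

$$
N=\min\{n,m\},\qquad \eta=\Big(\frac Nm\Big)^{1/3},\qquad \gamma=1-\alpha+\frac1{\ln (2N)},\qquad \rho(n,m,\alpha)=\frac{\gamma\,\eta^2}{\alpha+\eta}. \tag{1}
$$

**Theorem 1.** For all integers $n,m\ge1$ and all $\alpha\in[0,1]$,
$$\mathrm{Reg}(n,m,\alpha)=\Theta\big(\rho(n,m,\alpha)\big).$$
The lower bound uses only distributions with a positive density on an interval.

**Corollary 2.**

(a) Let $\bar\epsilon=\epsilon\big/\big(1-\alpha+\frac1{\ln(2n)}\big)$. If $\bar\epsilon\le c$, the sample complexity is
$$\Theta\big(n\min\{\bar\epsilon^{-3},(\alpha\bar\epsilon)^{-3/2}\}\big).$$

(b) For MHR bidders and $\epsilon\le c$, the supremum of the sample complexity over all $n$ is $e^{\Theta(1/\epsilon)}$.

By (b), the near-linear dependence on $n$ in MHR lower bounds holds only when $\epsilon$ is small in terms of $n$.

The upper bound is attained by the *$k$-trimmed auction*. It deletes the $k$ largest samples of each bidder and runs Myerson's auction for the empirical distributions of the remaining samples. Section 2 gives the exact definition.

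**Theorem 3.** Let $\lambda\ge6$, $m\ge3\lambda$ and $k=\lceil\lambda\max\{1,(m/(\lambda n))^{1/3}\}\rceil$. For every $\alpha\in[0,1]$ and all $F_i\in\mathcal D_\alpha$, the $k$-trimmed auction satisfies
$$\mathrm{OPT}-\mathrm{Rev}\le C\rho(n,m/\lambda,\alpha)\,\mathrm{OPT},$$
both in expectation and with probability at least $1-e^{-\lambda}$.

Confidence $1-\delta$ therefore costs a factor $O(1+\log(1/\delta))$ in the sample size. We do not claim that this factor is optimal.

The method also applies to bounded values without regularity.

**Theorem 4.** Let the $F_i$ be arbitrary distributions on $[0,H]$, with $H\ge1$. Let $\epsilon\le1/3$, $\lambda\ge6$, $m\ge\lambda nH/\epsilon^2$ and $k=\lceil\lambda/\epsilon\rceil$. The $k$-trimmed auction satisfies $\mathrm{OPT}-\mathrm{Rev}\le C\epsilon(\mathrm{OPT}+1)$, both in expectation and with probability at least $1-e^{-\lambda}$.

Thus $O(n/\epsilon^2)$ samples give additive error $\epsilon$ on $[0,1]$, and $O(nH/\epsilon^2)$ samples give relative error $\epsilon$ on $[1,H]$. Both bounds match the lower bounds of [GHZ] and remove two logarithmic factors from their upper bounds.

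### Method and credit

The main new step is a reduction from learning an auction to single-bidder pricing with a production cost (Section 3). It loses only a constant factor, so the fast rates given by curvature of the revenue curve survive competition among bidders.

Several ingredients come from earlier work.

- Discarding top samples, and scoring very high bids at face value, come from [CR]. Unlike [CR], we re-rank the retained samples. This shades the quantiles downward, in the spirit of [RS, GHZ].
- Combining curvature with correlated errors at nearby prices is the idea of [HMR]. Maximal inequalities replace union bounds for one bidder in [JTWZ].
- Our lower bound perturbs the base distributions of [CR], within the design of [GHZ] in which many two-type bidders compete with a known bidder.

## 2. Preliminaries and the auction

For a distribution on $[0,\infty)$, let
$$Q(p)=\Pr[V\ge p],\qquad v(q)=\sup\{p:Q(p)\ge q\},\qquad R(q)=qv(q),\quad R(0)=0.$$
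We realize each value and each sample as $v(U)$ with $U$ uniform on $(0,1)$. Then $v(U)\ge p$ if and only if $U\le Q(p)$.

Formally, $\mathcal D_\alpha$ consists of the distributions for which $R$ is continuous and concave on $(0,1]$ and $R'-\alpha v$ is nonincreasing. When there is a positive density, $R'(q)=\varphi(v(q))$ almost everywhere, so this includes the class of [CR]. Since $R'\le v$, the class is closed under capping $V\mapsto\min\{V,H\}$.

**All distributions are assumed bounded until the last step of the proof of Theorem 3.** Let $\bar R$ be the least concave majorant of $R$, and let $X=\bar R'(U)$ be the ironed virtual value. Myerson's theorem [M] states that
$$\mathrm{OPT}=\mathbb E\max\{0,X_1,\dots,X_n\}.$$
For a *cost* $t\ge0$, define
$$\Pi(t)=\mathbb E(X-t)^+=\max_q\,(R(q)-tq),\qquad G(t)=\mathbb E[X\mathbf 1\{X>t\}].$$

### Score auctions

A *score function* is a nondecreasing map $\psi:[0,\infty)\to[-\infty,\infty)$ that is unbounded above and satisfies $\psi(z)\le z$. Given score functions $\psi_i$, put $Y_i=\psi_i(V_i)$. Represent "no sale" by an index $0$ with $X_0=Y_0=0$.

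The *score auction* selects the index with the largest $Y_i$, breaking ties in a fixed order. The winner pays the infimum of her winning bids. This auction is truthful.

The score functions will be random. We write $\mathbb E_V$ and $\Pr_V$ for expectation and probability over the fresh values only.

Fix one bidder and a cost $t\ge0$. Her two *sale sets* are $\{\psi>t\}$ and $\{\psi\ge t\}$. A sale set $I$ has price $\hat p=\inf I\ge t$, sale probability $\hat q=\Pr_V[V\in I]$, and profit $P=(\hat p-t)\hat q$. Up to a null set, $\{V\in I\}=\{U\le\hat q\}$. Hence

$$0\le P\le R(\hat q)-t\hat q\le\mathbb E_V[(X-t)\mathbf 1\{V\in I\}]\le\Pi(t). \tag{2}$$

The *pricing regret* $r(t)$ is the larger of the two values of $\Pi(t)-P$. Also define
$$\Gamma(t)=\mathbb E_V[X\mathbf 1\{X>t,\,Y>t\}],$$
$$L(x,y,t)=(x-t)^+\mathbf 1\{y\le t\}+(t-x)^+\mathbf 1\{y\ge t\}.$$
From (2) we get

$$r\le\Pi\le G,\qquad \Gamma\le G,\qquad \Pi\le\Gamma+r,\qquad \mathbb E_VL(X,Y,t)\le2r(t). \tag{3}$$

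For the last inequality, use $\{\psi>t\}$ to bound the first term of $L$ and $\{\psi\ge t\}$ to bound the second.

### The $k$-trimmed auction

Let $s_1\ge\dots\ge s_m$ be one bidder's samples, and let $k<m$. Take the least concave majorant of the points $(0,0)$ and $(j,\,js_{k+j})$ for $1\le j\le m-k$. Let $\sigma_j$ be its slope on $[j-1,j]$. Set

$$
\psi(z)=\begin{cases}z,& z\ge s_{k+1},\\ \sigma_j,& s_{k+j}\le z<s_{k+j-1},\quad j\ge2,\\ -\infty,& z<s_m.\end{cases}
$$

We have $\sigma_1=s_{k+1}$. If $j'\ge j$ is the right end of the linear piece containing $[j-1,j]$, concavity gives $\sigma_j\le s_{k+j'}\le s_{k+j}$. So $\psi$ is a score function. The $k$-trimmed auction is the score auction with these scores, which can be computed in time $O(nm\log m)$.

Let $M(q)$ be the fraction of this bidder's sample uniforms that are at most $q$, and let $\kappa=k/m$. The sale sets are as follows.

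- If $t<s_{k+1}$, each sale set is $[s_{k+j},\infty)$ for some $j\ge1$ maximizing $j(s_{k+j}-t)$. In particular, $\hat q=Q(\hat p)$ and $M(\hat q)>\kappa$.
- If $t\ge s_{k+1}$, the sale sets are $(t,\infty)$ and $[t,\infty)$.

In both cases,

$$\hat p\ \text{ maximizes }\ \hat\pi(p):=(p-t)\big(M(Q(p))-\kappa\big)^+\ \text{ over }p\ge t. \tag{4}$$

## 3. From many bidders to one

We first charge the loss in virtual value to pricing mistakes. Each mistake is measured at a cost that depends only on the other bidders.

**Lemma 5.** Let $x_i\in\mathbb R$ and $y_i\in[-\infty,\infty)$ for $0\le i\le n$, with $x_0=y_0=0$. Put
$$S_i^1=\max_{l\ne i}x_l,\qquad S_i^2=\max_{l\ne i}y_l,\qquad S_i^3=\max_{l\ne i}\frac{x_l+y_l}2 .$$
If $j$ maximizes $y_j$, then
$$\max_i x_i-x_j\le3\sum_{s=1}^3\sum_{i=1}^nL(x_i,y_i,S_i^s).$$

*Proof.* Since $L(0,0,t)=0$ for all real $t$, a positive term found below never has index $0$. Let $i$ maximize $x_i$, and assume $x_i>x_j$. Translate and rescale all the numbers so that $x_j=0$ and $x_i=1$. It suffices to find one term that is at least $1/3$.

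- If $y_j\ge1$, then $L(x_j,y_j,S_j^1)=1$.
- If $y_j\le2/3$, then $L(x_i,y_i,S_i^2)=1-y_j\ge1/3$.
- If $S_j^2\ge1/3$, then $L(x_j,y_j,S_j^2)=S_j^2\ge1/3$.

Otherwise $2/3<y_j<1$, and $y_l<1/3$ for all $l\ne j$. The midpoint $(x_j+y_j)/2$ lies in $(1/3,1/2)$, and every other midpoint is below $2/3$. Thus $y_i<1/3<S_i^3<2/3$, which gives $L(x_i,y_i,S_i^3)>1/3$. ∎

**Proposition 6.** Let $\psi_1,\dots,\psi_n$ be independent random score functions, independent of the fresh values. Let $\lambda\ge6$, $\beta\ge0$, $\rho_0>0$ and $K\ge1$, and put
$$h_i(t)=\Gamma_i(t)+\frac{t+\beta}n.$$
Suppose that for every $i$ and every $t\ge0$ there is a nonrandom $B\ge0$ such that

$$\Pr\big[r_i(t)>e^{3(\xi-1)}\rho_0B\big]\le10e^{-\lambda\xi}\quad\text{for all }\xi\ge1, \tag{A}$$

$$\Pr[B>Kh_i(t)]\le10e^{-\lambda}. \tag{B}$$

Then $\mathrm{OPT}-\mathrm{Rev}\le CK\rho_0(\mathrm{OPT}+\beta)$, both in expectation and with probability at least $1-e^{-\lambda}$.

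Moreover, if $B=\Pi_i(t)+(t+\beta)/n$ and $\rho_0\le1/2$, then (A) implies (B) with $K=2$.

*Proof.* The last statement follows from $B\le h_i(t)+r_i(t)$, which holds by (3), and from (A) with $\xi=1$.

Put $\nu=K\rho_0$ and $\delta=40e^{-\lambda}\le1$. We may assume $\nu\le1$. By scaling, assume $\mathrm{OPT}+\beta=1$. Write $\bar X=\max_{i\ge0}X_i$ and $\bar Y=\max_{i\ge0}Y_i$, and define $S_i^s$ from $(X,Y)$ as in Lemma 5. For $i\ge1$, the cost $S_i^s$ is nonnegative and independent of $(\psi_i,U_i)$.

*Step 1: the loss is bounded by pricing regrets.* Condition on all score functions and on the other bidders' values. Bidder $i$ then wins exactly on one of her sale sets at cost $S_i^2$. By (2), her expected payment $\hat p\hat q$ is at least the expectation of $X_i\mathbf 1\{i\text{ wins}\}$, minus $r_i(S_i^2)$. Combining this with Lemma 5 and (3) gives

$$\mathrm{OPT}-\mathrm{Rev}\le7\sum_{s=1}^3\sum_{i=1}^n\mathbb E_V\,r_i(S_i^s). \tag{5}$$

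*Step 2: the regret in excess of $\nu h_i$ is small.* Fix $i$ and $t$. Integrating (A) gives
$$\mathbb E(r_i-\rho_0B)^+\le10e^{-\lambda}\rho_0B\int_1^\infty z^{-\lambda/3}\,dz\le10e^{-\lambda}\rho_0B.$$
Also,
$$(r_i-\nu h_i)^+\le(r_i-\rho_0B)^++\rho_0B\,\mathbf 1\{B>Kh_i\},$$
and (B) implies $B\le2K\,\mathbb Eh_i$. Therefore

$$\mathbb E\big(r_i(t)-\nu h_i(t)\big)^+\le\delta\nu\,\mathbb Eh_i(t). \tag{6}$$

*Step 3: large costs.* For $t\ge2$, Markov's inequality gives $\Pr[S_i^1\le t]\ge1/2$. The events $\{X_i>t\ge S_i^1\}$ are disjoint, so $\sum_iG_i(t)\Pr[S^1_i\le t]\le\mathbb E\bar X\le1$. Hence

$$\sum_iG_i(t)\le2\quad\text{and}\quad\sum_ih_i(t)\le3+t\le3t\qquad(t\ge2). \tag{7}$$

Set $\tau=2/\nu$ and $a_i=1/n+G_i(2)$, so that $\sum_ia_i\le3$. Define
$$\tilde h_i(t)=\Gamma_i(t)+\frac1n+a_i\min\{t,\tau\},\qquad e_i(t)=\big(r_i(t)-\nu h_i(t)\big)^+\mathbf 1\{t\le\tau\}.$$
For $t\le\tau$ we have $h_i(t)\le\tilde h_i(t)$. For $t>\tau$ we have $r_i(t)\le G_i(2)\le\nu\tilde h_i(t)$. So for all $t\ge0$,

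$$r_i(t)\le\nu\tilde h_i(t)+e_i(t),\qquad\mathbb Ee_i(t)\le\delta\nu\,\mathbb E\tilde h_i(t). \tag{8}$$

*Step 4: the top score.* By (3), $\Pr_V[Y_i>t,\,X_i\le t/2]\le4r_i(t)/t$. Using (7),
$$\mathbb E_V\min\{\bar Y,\tau\}\le2+\int_2^\tau\Big(\Pr[\bar X>t/2]+\frac4t\sum_ir_i(t)\Big)dt\le28+T_0,$$
where $T_0=\int_2^\tau\frac4t\sum_ie_i(t)\,dt$. By (6) and (7), $\mathbb ET_0\le24\delta$.

*Step 5: summing over bidders.* For each $s$ we have $S_i^s\ge\max_{l\ne i}\min\{X_l,Y_l\}$. So at most one $i$ satisfies $\min\{X_i,Y_i\}>S_i^s$, and
$$\sum_i\mathbb E_V\Gamma_i(S_i^s)=\mathbb E_V\sum_iX_i\mathbf 1\{\min\{X_i,Y_i\}>S_i^s\}\le\mathbb E\bar X\le1.$$
Since $\min\{S_i^s,\tau\}\le\bar X+\min\{\bar Y,\tau\}$, Step 4 gives
$$\sum_i\mathbb E_V\tilde h_i(S_i^s)\le89+3T_0.$$
Because $S_i^s$ is independent of $\psi_i$, (8) now gives $\sum_i\mathbb Ee_i(S_i^s)\lesssim\delta\nu$.

Substituting into (5) yields $\mathrm{OPT}-\mathrm{Rev}\le C\nu+T$, where $T\ge0$ and $\mathbb ET\lesssim e^{-\lambda}\nu$. Taking expectations proves the first conclusion. Markov's inequality for $T$ proves the second. ∎

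## 4. One bidder with a cost

Fix one bidder with the $k$-trimmed score, and fix a cost $t\ge0$ with $\Pi=\Pi(t)>0$. Write
$$\pi(q)=R(q)-tq,\qquad D(q)=M(q)-q.$$

### Concentration

**Lemma 7.** Fix $a\in(0,1]$, $\theta\in(0,1/2]$ and $x>0$, and let
$$b=\frac{x/\theta+k}{ma}.$$
With probability at least $1-10e^{-x}$, the following hold for all $q\in[0,1]$:

$$M(q)-\kappa\le e^{x/k}q,\qquad|D(q)-D(a)|\le\theta|q-a|+ba,\qquad|D(a)|+\kappa\le(\theta+b)a. \tag{9}$$

On this event, if $\pi(a)\ge0$, both sale sets satisfy

$$e^{x/k}P\ge\hat\pi(\hat p)\ge(1-\theta-b)\,\pi(a). \tag{10}$$

On the same event, whatever the sign of $\pi(a)$,

$$r(t)\le\Pi-\pi(a)+(x/k+\theta+b)\,\Pi. \tag{11}$$

*Proof.* First replace the $m$ uniform points by a Poisson process of rate $m$. Let $\mathcal N(s)$ count its points in an interval of length $s$ growing from a fixed endpoint. For every real $\omega$, the process $\exp(\omega\mathcal N(s)-(e^\omega-1)ms)$ is a nonnegative martingale of mean one. By Ville's maximal inequality, it exceeds $e^x$ with probability at most $e^{-x}$.

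Take $\omega=x/k$, start at $0$, and use $e^\omega-1\le\omega e^\omega$. This gives
$$\Pr[\exists s:\ \mathcal N(s)>k+e^{x/k}ms]\le e^{-x}.$$
Next take $\omega=\pm\theta$, start at $a$ in either direction, and use $e^\omega-1\le\omega+\omega^2$. This gives four bounds of the form
$$\Pr[\exists s:\ \pm(\mathcal N(s)-ms)>\theta ms+x/\theta]\le e^{-x}.$$

Each of these five events is monotone, increasing or decreasing, under adding points. The integer $m$ is a median of the Poisson($m$) distribution. So with exactly $m$ points each probability is at most $2e^{-x}$; this is the standard comparison in [MU, Chapter 5].

Outside the five events, the first bound in (9) holds, and $|D(q)-D(a)|\le\theta|q-a|+x/(\theta m)$ for all $q$. This gives the second bound, and taking $q=0$ gives the third.

The first inequality in (10) follows from the first bound in (9). The second follows from (4) by comparing with $p=v(a)$, for which $Q(p)\ge a$. Finally, (11) follows from (10), $P\ge0$ and $e^{-x/k}\ge1-x/k$. It is trivial when $\pi(a)<0$. ∎

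### The shape of the profit curve

For the rest of this section, let the distribution lie in $\mathcal D_\alpha$. Put
$$q^*=\Pr[X>t]>0,\qquad p^*=v(q^*),\qquad w=p^*-t.$$
Then $q^*$ maximizes the concave function $\pi$, and $\Pi=q^*w$ and $G=q^*p^*$.

**Lemma 8.** For $0<u\le1/q^*$:

(a) $\pi(uq^*)\le\big(1-\frac\alpha8\min\{|u-1|,1\}^2\big)\Pi$.

(b) If $\alpha\ge1/2$, then $\pi(uq^*)\le2\sqrt u\,\Pi$.

In addition:

(c) $\alpha w\le2t+4\Pi$.

(d) If $q^*<1$, then $w\le\big(1-\alpha+\frac1{\ln(1/q^*)}\big)p^*$.

*Proof.* We have $\pi'>0$ to the left of $q^*$ and $\pi'\le0$ to the right. The function $\pi'-\alpha v$ is nonincreasing and $v$ is continuous. So $\pi'(q)-\alpha(v(q)-p^*)$ is nonnegative for $q<q^*$ and nonpositive for $q>q^*$. In terms of $f(u)=\pi(uq^*)/\Pi$, this says that $f'-\alpha f/u+\alpha$ is nonnegative for $u<1$ and nonpositive for $u>1$.

Let
$$J(u)=\int_1^us^{\alpha-2}\,ds,\qquad g(u)=u(1-J(u)).$$
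Then $g(1)=1$ and $g'=-\alpha J=\alpha g/u-\alpha$. The derivative of $u^{-\alpha}(f-g)$ is $u^{-\alpha}(f'-\alpha f/u+\alpha)$. So $u^{-\alpha}(f-g)$ is maximized at $u=1$, where it vanishes. Hence $f\le g$.

(a) The function $g$ is concave, $g'(1)=0$, and $g''=-\alpha u^{\alpha-2}\le-\alpha/4$ on $(0,2]$.

(b) The distribution lies in $\mathcal D_{1/2}$, and for $\alpha=1/2$ we have $g(u)=2\sqrt u-u$.

(c) Since $g\le1$ and $g'(2)\le-\alpha/2$, we have $g(u)\le2-\alpha u/2$ for all $u>0$. Now use $-t\le\pi(1)\le\Pi\,g(1/q^*)$.

(d) The inequality $-t\le\Pi\, g(1/q^*)$ says that $wJ(1/q^*)\le p^*$. From $1-e^{-z}\ge z/(1+z)$ we get $1/J(u)\le1-\alpha+1/\ln u$ for $u>1$. ∎

### A second-order regret bound

**Lemma 9.** Let $\alpha>0$, and suppose that (9) holds with $a=q^*$.

(a) $r(t)\lesssim\big((x/k+\theta)^2/\alpha+b\big)\Pi$.

(b) If $\alpha\ge1/2$, then $r(t)\lesssim e^{2x/k}(\theta^2+b)\Pi$.

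(c) If $\alpha\ge1/2$ and $b\le1/4$, both sale sets have $\hat q\ge e^{-2x/k}q^*/64$.

*Proof.* Since $r\le\Pi$, we may assume $b\le1/4$. Then (10) gives $\hat\pi(\hat p)>0$, so $t<s_{k+1}$. Fix a sale set and put
$$y=1-P/\Pi,\qquad u=\hat q/q^*,\qquad\omega=(\hat p-t)/w,\qquad\bar\omega=\max\{1,\omega\}.$$
Then $u\omega=1-y$. By (2) and Lemma 8(a),

$$\min\{|u-1|,1\}\le\sqrt{8y/\alpha}. \tag{12}$$

By (4), $(M(\hat q)-\kappa)\,\omega\ge M(q^*)-\kappa$. Rearranging and applying (9),
$$y\le\omega\,\frac{D(\hat q)-D(q^*)}{q^*}+(\omega-1)\,\frac{D(q^*)-\kappa}{q^*}\le\omega\big(\theta|u-1|+b\big)+|\omega-1|(\theta+b).$$
We bound the right side using three facts:

- $|\omega-1|\le\bar\omega$;
- $|\omega-1|\le\omega|u-1|+y$, because $\omega-1=\omega(1-u)-y$;
- $\omega|u-1|\le\bar\omega\min\{|u-1|,1\}$, because $\omega u\le1$.

Together with (12), these give $y\le2\theta\bar\omega\sqrt{8y/\alpha}+\theta y+2\bar\omega b$. Recall that $\theta\le1/2$, and that $y\le A_1\sqrt y+A_2$ implies $y\le A_1^2+2A_2$. We obtain

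$$y\le128\,\bar\omega^2\theta^2/\alpha+8\,\bar\omega b. \tag{13}$$

For (a), if $u\ge1/2$ then $\bar\omega\le2$, and (13) suffices. If $u<1/2$, then $y\ge\alpha/32$ by (12). In that case (11) gives $y\le(x/k+\theta)\sqrt{32y/\alpha}+b$, which also suffices.

For (b) and (c), inequality (10) and Lemma 8(b) give
$$\tfrac14e^{-x/k}\le1-y\le2\sqrt u.$$
This proves (c). It also gives $\omega=(1-y)/u\le4/(1-y)\le16e^{x/k}$, so (b) follows from (13). ∎

## 5. The upper bounds

### Proof of Theorem 3

In this proof, $N,\eta,\gamma,\rho$ are the quantities in (1) with $m/\lambda$ in place of $m$. Thus
$$\lambda/\eta\le k\le2\lambda/\eta<m,\qquad\lambda/m=\eta^3/N.$$
We may assume that $\rho$ is smaller than a suitable universal constant, since otherwise the claim is trivial. If $\eta<1$ then $N=n$. This is the case whenever $\alpha<1/2$, because $\eta=1$ would then give $\rho\ge1/3$.

We apply Proposition 6 with $\beta=0$, $\rho_0=C\rho$, a universal $K$, and
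$$B=\begin{cases}\Pi(t)+t/n,&\alpha<1/2,\\ G(t)+t/n,&\alpha\ge1/2.\end{cases}$$
Fix a bidder and a cost $t$. If $\Pi=0$, then $r=G=0$ and both hypotheses hold trivially. So assume $\Pi>0$.

**Verifying (A).** Let $\xi\ge1$ and $x=\lambda\xi$, so that $x/k\le\xi\eta$. It suffices to choose nonrandom $a$ and $\theta$ such that $r\lesssim e^{3\xi}\rho B$ on the event of Lemma 7. Unless stated otherwise, we take $\theta=\eta/2$, which gives
$$b\le\frac{4\xi\eta^2}{Na}.$$

*Case 1: $\alpha<1/2$ and $\alpha\le\eta$.* Here $\rho\ge\eta/4$. Take $a=\max\{q^*,\eta/n\}$, so that $b\le4\xi\eta$. We can write $a=(1-s)q^*+s$ with $0\le s\le\eta/n$. Concavity and $\pi(1)\ge-t$ give $\Pi-\pi(a)\le\eta(\Pi+t)/n$. By (11), $r\lesssim\xi\eta B$.

*Case 2: $\eta<\alpha<1/2$.* Here $\rho\ge\eta^2/(4\alpha)$. Take $a=q^*$. Lemmas 9(a) and 8(c) give
$$r\lesssim\xi^2\eta^2\Big(\frac\Pi\alpha+\frac wn\Big)\lesssim\xi^2\,\frac{\eta^2}\alpha\,B.$$

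In the remaining two cases $\alpha\ge1/2$, so $\rho\ge\gamma\eta^2/2$. We take $a=q^*$ in both.

*Case 3: $q^*\ge(2N)^{-1/2}$.* Take $\theta=\eta N^{-1/6}/2$. Then
$$b\le4\xi\eta^2N^{-5/6}/q^*\le6\xi\eta^2N^{-1/3}.$$
Lemma 9(b) gives $r\lesssim e^{3\xi}\eta^2N^{-1/3}\Pi$. This suffices because $N^{-1/3}\lesssim1/\ln(2N)\le\gamma$.

*Case 4: $q^*<(2N)^{-1/2}$.* Lemma 8(d) gives $w\le2\gamma p^*$, and hence $\Pi\le2\gamma G$. If $\eta=1$, then $r\le\Pi\le4\rho B$. Otherwise $N=n$, and Lemma 9(b) gives
$$r\lesssim e^{3\xi}\eta^2\Big(\Pi+\frac wn\Big)\lesssim e^{3\xi}\gamma\eta^2\Big(G+\frac{p^*}n\Big).$$
By Lemma 8(c), $p^*=t+w\le5t+8\Pi$. So the last bracket is $O(B)$.

**Verifying (B).** For $\alpha<1/2$, this is the last statement of Proposition 6.

Let $\alpha\ge1/2$ and put $\hat q=\Pr_V[Y>t]$. By concavity of $R$,
$$\Gamma=R(\min\{\hat q,q^*\})\ge\min\{1,\hat q/q^*\}\,G.$$
It therefore suffices to show that $\hat q\gtrsim q^*$ with probability at least $1-10e^{-\lambda}$.

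If $q^*\ge12\kappa$, apply Lemma 7 with $a=q^*$, $\theta=1/2$ and $x=\lambda\le k$. Then $b\le1/4$, and Lemma 9(c) gives the claim.

If $q^*<12\kappa$, note that
$$\Pr[M(\kappa/8)\ge\kappa]\le\binom mk(\kappa/8)^k\le(e/8)^k\le e^{-\lambda}.$$
Suppose $M(\kappa/8)<\kappa$. If $t<s_{k+1}$, then $M(\hat q)>\kappa$, so $\hat q>\kappa/8>q^*/96$. If $t\ge s_{k+1}$, then $\hat q=\Pr[V>t]\ge q^*$, because $p^*>t$.

Proposition 6 now proves the theorem for bounded distributions.

**Unbounded distributions.** Cap all values and samples at $H$. The capped distributions lie in $\mathcal D_\alpha$; call their optimal revenue $\mathrm{OPT}_H$. Running any fixed auction on the capped values and applying Fatou's lemma shows that $\liminf_{H\to\infty}\mathrm{OPT}_H\ge\mathrm{OPT}$.

With probability tending to one, every sample is below $H$. The capped and uncapped samples then produce the same auction, and capping the fresh values cannot increase its revenue:

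- If at most one value is at least $H$, the winner and the payment are unchanged.
- If at least two values are at least $H$, the uncapped payment is at least $H$ and the capped payment is at most $H$.

Letting $H\to\infty$ gives both conclusions for the original distributions. ∎

### Proof of Theorem 4

We may assume $\epsilon\le1/8$. Fix a bidder and a cost with $\Pi>0$. Lemma 7 does not use regularity. Apply it with $a$ a maximizer of $\pi$, $\theta=\epsilon/2$ and $x=\lambda\xi$.

Then $x/k\le\xi\epsilon$. Since $\Pi/a\le H$, we also have $b\Pi\le4\xi\lambda H/(\epsilon m)\le4\xi\epsilon/n$. So (11) gives
$$r\le4\xi\epsilon\,(\Pi+1/n).$$
Thus (A) holds with $\beta=1$, $B=\Pi+(t+1)/n$ and $\rho_0=4\epsilon\le1/2$. Proposition 6 completes the proof. ∎

## 6. The lower bound

We prove that $\mathrm{Reg}(n,m,\alpha)\gtrsim\rho(n,m,\alpha)$, with $N,\eta,\gamma$ as in (1).

If $\alpha<\eta/2$, replace $\alpha$ by $\eta/2$. This shrinks the class and changes $\rho$ by at most a constant factor. So assume $\alpha\ge\eta/2$. We will show a relative loss of $\Omega(\gamma\eta^2/\alpha)$.

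### The distributions

A positive function $\mu$, the inverse hazard rate, defines a survival function $S(z)=\exp(-\int_0^z1/\mu)$. The density is $S/\mu$ and the virtual value is $z-\mu(z)$.

Start with $\mu_0(z)=1+(1-\alpha)z$, whose virtual value is $\alpha z-1$. Its survival function $S_0$ satisfies
$$q_\alpha:=S_0(1/\alpha)=\alpha^{1/(1-\alpha)},\qquad \alpha/e\le q_\alpha\le\min\{\alpha,1/e\},$$
where $q_1=1/e$. Choose $p\ge1/\alpha$ with $S_0(p)=q:=q_\alpha/N$, and set
$$t=\alpha p-1\ge0,\qquad w=\mu_0(p)=p-t,\qquad s=\frac\eta{20\alpha}\le\frac1{10},$$
$$\zeta=\frac{\alpha sw}2,\qquad a=p-2sw>0,\qquad I=[a,a+sw).$$
Define $F_+$ and $F_-$ by
$$\mu_+(z)=\mu_0(z)-6\zeta\,\mathbf 1\{z\ge a\},\qquad\mu_-(z)=\mu_0(z)-6\zeta\,\mathbf 1\{z\ge a+sw\}.$$

For $z\ge a$ we have $\mu_0(z)\ge0.8w$. Since $6\zeta\le0.3w$, it follows that $\mu_\pm(z)\ge w/2$. Each virtual value $\varphi_\pm$ equals $\alpha z-1$ plus one upward jump, so both distributions are $\alpha$-strongly regular. They have finite means and the following properties.

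1. They agree below $a$, where $\varphi_\pm\le t-4\zeta$.
2. On $I$, $\varphi_-\le t-2\zeta$ and $\varphi_+\ge t+2\zeta$.
3. $q\le S_\pm(a)\le e^{1/4}q\le1.3q$.
4. On $I$, $w/2\le\mu_\pm\le w$. So both densities are at least $qe^{-2s}/w\ge q/(2w)$ there.

The hazard rates $\chi_\pm=1/\mu_\pm$ differ only on $I$. Using $\ln z\le z-1$,
$$
\begin{aligned}
\mathrm{KL}(F_-\|F_+)&=\int_IS_-\Big(\chi_-\ln\frac{\chi_-}{\chi_+}-\chi_-+\chi_+\Big)\le\int_I\frac{S_-}{\mu_+}\Big(\frac{6\zeta}{\mu_-}\Big)^2\\
&\le100\,q\alpha^2s^3\le\frac{\eta^3}{80N}=\frac1{80m}.
\end{aligned}
$$
By Pinsker's inequality, the laws of $m$ samples from $F_+$ and from $F_-$ have total variation distance at most $1/2$.

### The instance

Take $d=\max\{1,N-1\}$ *uncertain* bidders. Each independently has distribution $F_+$ or $F_-$, with probability $1/2$ each.

The other $n-d$ bidders are uniform on $[t,t+\zeta]$. They are MHR, and their virtual values lie in $[t-\zeta,t+\zeta]$. There is at least one such bidder unless $n=1$, in which case $t=0$. So some option, possibly no sale, always has virtual value at least $t-\zeta$.

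By Myerson's lemma [M], the expected revenue of any auction is at most its expected virtual welfare, and $\mathrm{OPT}=\mathbb E\max\{0,\varphi_1,\dots,\varphi_n\}$. So an auction with allocation probabilities $x_i$ loses at least
$$\mathbb E\Big[\max\{0,\varphi_1,\dots,\varphi_n\}-\sum_i\varphi_ix_i\Big].$$
The integrand is nonnegative.

For an uncertain bidder $i$, let $E_i$ be the event that $V_i\in I$ and all other uncertain bidders have values below $a$. These events are disjoint. The condition on the other bidders has probability at least $1-1.3Nq\ge1/2$. On $E_i$, properties 1 and 2 show that the integrand is at least $\zeta(1-x_i)$ if $F_i=F_+$, and at least $\zeta x_i$ if $F_i=F_-$.

Fix the other bidders' distributions. Let $A\in[0,1]$ be the average of $x_i$ when $V_i$ is uniform on $I$ and the other values are conditioned as in $E_i$. As a function of the samples and the learner's randomness, $A$ is the same whether $F_i$ is $F_+$ or $F_-$. The total variation bound gives
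$$\mathbb E_+[1-A]+\mathbb E_-[A]\ge1/2.$$
By property 4, the contribution of $E_i$, averaged over the choice of $F_i$, is at least
$$\zeta\cdot\frac12\cdot\frac q{2w}\cdot sw\cdot\frac14=\frac{\zeta qs}{16}.$$
Since $dq\ge\alpha/(2e)$, the total average loss is at least
$$\frac{d\zeta qs}{16}\gtrsim\alpha^2s^2w\gtrsim\eta^2w.$$
Hence every learner loses $\Omega(\eta^2w)$ on some fixed instance.

### Comparison with OPT

The set $\{\varphi_\pm>t\}$ is $[a_\pm,\infty)$, where $a_+=a$ and $a_-=a+sw$. Thus
$$\mathbb E(\varphi_\pm-t)^+=(a_\pm-t)S_\pm(a_\pm)\le1.3\,wq.$$
So on every instance,
$$\mathrm{OPT}\le t+\zeta+1.3\,dqw\le3\alpha p.$$
The relative loss is therefore $\Omega\big(\frac{\eta^2}\alpha\cdot\frac wp\big)$.

It remains to show that $w/p\gtrsim\gamma$. We have $w/p\ge1-\alpha$, which suffices when $\alpha<1/2$. When $\alpha\ge1/2$, we also have
$$\frac pw\le\int_0^p\frac{dz}{\mu_0(z)}=\ln\frac1q\le\ln(2eN).$$
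This completes the lower bound. ∎

## 7. Proofs of Theorem 1 and Corollary 2

Section 6 gives the lower bound in Theorem 1. For $m\ge18$, the upper bound is Theorem 3 with $\lambda=6$, since $\rho(n,m/6,\alpha)\lesssim\rho(n,m,\alpha)$. For $m<18$ it is trivial, since then $\rho\gtrsim1$.

For Corollary 2(a), let $\gamma_n=1-\alpha+1/\ln(2n)$. If $m\le n$, then $\rho\ge\gamma_n/2$, so $m$ samples are too few when $\bar\epsilon\le c$. If $m>n$, then
$$\rho=\Theta\Big(\gamma_n\min\big\{(n/m)^{1/3},\ \alpha^{-1}(n/m)^{2/3}\big\}\Big).$$
Solving for $m$ gives the claim.

For Corollary 2(b), we have $\rho(n,m,1)\le(N/m)^{2/3}/\ln(2N)\lesssim1/\ln(2m)$ for every $n$. For $n\ge m$ we have $\rho(n,m,1)=1/(2\ln(2m))$. ∎
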